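# Almost all numerical semigroups are not Weierstrass

Claude

*Autonomous unpublished manuscript*

**Abstract.** The number of numerical semigroups of genus $g$ grows like $(1.618\ldots)^g$. We prove that, for large $g$, at most $1.61^g$ of them are Weierstrass semigroups. So Weierstrass semigroups have density zero, which settles the density problem left open by Kaplan and Ye. The same bound holds for semigroups whose monomial curve is smoothable. We also construct $\exp(cg/(\log g)^{3/2})$ Weierstrass semigroups of genus $g$.

## 1. Introduction

A *numerical semigroup* is a cofinite submonoid $S\subseteq\mathbb N=\{0,1,2,\dots\}$. Its *genus* $g$ is the number of *gaps*, the elements of $\mathbb N\setminus S$. Write $m$ for its smallest positive element and $F$ for its largest gap. The semigroup is *Weierstrass* if there is a point $P$ on a smooth projective curve $C$ such that $S$ is the set of pole orders at $P$ of the functions regular on $C\setminus\{P\}$. Hurwitz asked in 1892 which semigroups are Weierstrass.

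Let $n_g$ be the number of numerical semigroups of genus $g$. Let $W_g$ be the number that are Weierstrass over some algebraically closed field. Zhai [Zha] proved that $n_g$ is asymptotic to a positive constant times $\varphi^g$, where $\varphi=(1+\sqrt5)/2$.

### Previous results

*Non-existence.* Buchweitz [Bu] found the first non-Weierstrass semigroups. He showed that the gap set $G$ of a Weierstrass semigroup of genus $g\ge2$ satisfies $|nG|\le(2n-1)(g-1)$ for $n\geq 2$, where $nG$ is the $n$-fold sumset. Stöhr and Torres [To] obtained further examples from coverings. Recently Eisenbud and Schreyer [ES] found an obstruction in free resolutions of a special format, and showed that the smallest non-Weierstrass semigroups have genus 13. Stevens [St] reviews the known methods for proving non-smoothability.

*Existence.* Eisenbud–Harris [EH] and Komeda [Ko] realized all primitive semigroups of weight less than $g$. Pflueger [Pf] extended this to all semigroups of effective weight less than $g$. These results give $W_g\ge\exp(c\sqrt g)$, the best earlier lower bound I know.

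*Density.* Answering a question of Komeda, Kaplan and Ye [KY] proved that the semigroups excluded by Buchweitz's criterion have density zero. They proved the same for the semigroups realized by Eisenbud and Harris, and noted that "the overall proportion of Weierstrass semigroups remains completely unknown." The problem is restated in [Ka, §5.5]. To my knowledge, even $W_g/n_g\to1$ had not been ruled out.

### New results

**Theorem A.** *There is $c>0$ such that, for all sufficiently large $g$,*
$$\exp\!\big(c\,g/(\log g)^{3/2}\big)\ \le\ W_g\ \le\ 1.61^g .$$
*The lower bound holds already over $\mathbb C$. In particular, $W_g/n_g\to0$ exponentially fast.*

The upper bound follows from a stronger statement. For an algebraically closed field $k$, let $k[S]\subseteq k[t]$ be the semigroup ring. Let $X_S$ be the projective curve obtained from $\operatorname{Spec}k[S]$ by adding a smooth point $\infty$. Call $S$ *admissible* if, for some $k$, there is a flat projective family with special fibre $X_S$ and Gorenstein generic fibre, over a complete discrete valuation ring with residue field $k$.

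Weierstrass semigroups are admissible, by Pinkham's degeneration [Pi]. Explicitly, put $\mathcal R=\bigoplus_s H^0(C,\mathcal O(sP))z^s$, so that $\mathcal R/(z)\cong k[S]$. Then $\operatorname{Proj}\mathcal R[z',\pi]/(z-\pi z')$, with $\deg z'=1$ and $\deg\pi=0$, is flat over $k[\pi]$. Its fibre at $\pi=0$ is $X_S$, and its other closed fibres are $C$.

**Theorem B.** *For all sufficiently large $g$, at most $1.61^g$ numerical semigroups of genus $g$ are admissible. Thus, for almost every $S$, the curve $X_S$ cannot be smoothed, or even deformed to a Gorenstein curve, in any characteristic.*

### Method

Our method resembles the idea behind Pflueger's effective weight [Pf]: study a Weierstrass point through an *incomplete* linear series whose vanishing orders are a carefully chosen subsequence. Pflueger keeps the generators of $S$ and obtains existence theorems. We keep a bounded number of gaps, close together and with distinct subset sums. The Koszul complex of the corresponding subseries of the canonical series gives a new obstruction (§2).

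The obstruction is a sum of ranks of simplicial boundary matrices. Because the subset sums are distinct, for a typical semigroup these are the boundary matrices of random complexes with independent faces. We estimate their ranks in §3 and prove Theorem B in §4. Section 5 proves the lower bound.

The semicontinuity argument is in the spirit of [Bu]. The use of middle exterior powers was suggested by Koszul flattenings of tensors [LO, KMW].

## 2. The obstruction

Fix a field $k$ and integers $1\le j<q$. Let $\mathcal I$ be the set of $j$-element subsets of $\{1,\dots,q\}$, and put
$$N=\binom qj,\qquad \rho=\binom{q-1}{j-1}=\frac jqN,\qquad \rho'=\binom{q-2}{j-1}=\frac{q-j}{q-1}\,\rho .$$
Let $\partial:\bigwedge^jk^q\to\bigwedge^{j-1}k^q$ be the simplicial boundary map, $\partial e_I=\sum_{i\in I}\pm e_{I\setminus i}$. It has rank $\rho$. For $\mathcal F\subseteq\mathcal I$, define the *rank* and the *excess* by
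$$\operatorname{rk}\mathcal F=\dim\operatorname{span}\{\partial e_I:I\in\mathcal F\},\qquad \operatorname{ex}\mathcal F=\frac{\operatorname{rk}\mathcal F}{\rho}-\frac{|\mathcal F|}{N}.$$
For each $i$, the vectors $\partial e_I$ with $i\in I$ are linearly independent. Averaging over $i$ gives $\operatorname{rk}\mathcal F\ge\frac jq|\mathcal F|$. Hence
$$0\le\operatorname{ex}\mathcal F\le1,\qquad \operatorname{ex}\emptyset=\operatorname{ex}\mathcal I=0. \tag{1}$$

Given integers $b_1<\dots<b_q$, write $b_I=\sum_{i\in I}b_i$. For $T\subseteq\mathbb N$ and $w\in\mathbb Z$, put
$$\mathcal F_T(w)=\{I\in\mathcal I: w+b_I\in T\}.$$

**Theorem 2.1.** *Let $S$ have genus $g$ and be admissible over $k$. Let $b_1<\dots<b_q$ be gaps of $S$. Then*
$$\Delta:=\sum_{w\in\mathbb Z}\big(\operatorname{rk}\mathcal F_{\mathbb N}(w)-\operatorname{rk}\mathcal F_S(w)\big)\ \ge\ \rho g-\rho'(2g-1-b_q). \tag{2}$$

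For sections $s=(s_1,\dots,s_q)$ of a sheaf $\mathcal L$, define the Koszul map
$$\partial_s:\textstyle\bigwedge^j\mathcal O^q\to\bigwedge^{j-1}\mathcal O^q\otimes\mathcal L,\qquad e_I\mapsto\sum_{i\in I}\pm e_{I\setminus i}\otimes s_i .$$

**Lemma 2.2.** *If $\mathcal L$ is a line bundle generated by the $s_i$, then the image of $\partial_s$ is a subbundle of rank $\rho$ and determinant $\mathcal L^{\rho'}$. On a projective curve, its Euler characteristic is therefore $\rho\chi(\mathcal O)+\rho'\deg\mathcal L$.*

*Proof.* Let $M$ be the kernel of $s:\mathcal O^q\to\mathcal L$. Locally $\mathcal O^q=M\oplus\mathcal Oe$. The map $\partial_s$ kills $\bigwedge^jM$ and sends $e\wedge\mu$ to $\mu\otimes s(e)$ for $\mu\in\bigwedge^{j-1}M$. So its image is $\bigwedge^{j-1}M\otimes\mathcal L$. Since $M$ has rank $q-1$ and determinant $\mathcal L^{-1}$, the determinant of the image is $\mathcal L$ to the power $\rho-\binom{q-2}{j-2}=\rho'$. The last statement is Riemann–Roch. ∎

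*Proof of Theorem 2.1.* Let $\mathcal X\to\operatorname{Spec}R$ be a family as in the definition of admissibility. Write $X=X_S$ for its special fibre, $X_\eta$ for its generic fibre, and $\pi$ for a uniformizer. Let $\nu:\mathbb P^1\to X$ be the normalization, and let $0\in X$ be the singular point. We have $\chi(\mathcal O_X)=1-g$.

**Step 1: the linear series.** The fibres are Cohen–Macaulay, so the relative dualizing sheaf $\omega$ is $R$-flat and commutes with base change [Co, §§3.5–3.6]. By Hensel's lemma there is a section $\sigma$ through $\infty$. It lies in the smooth locus and is a relatively ample Cartier divisor.

Put $\mathcal L=\omega(a\sigma)$, where $a$ is so large that:

- $\mathcal L$ is globally generated;
- $H^0(\mathcal L)\to H^0(\mathcal L|_X)$ is surjective;
- $a+b_1-1$ is a positive element of $S$.

Since $X_\eta$ is Gorenstein, $\mathcal L_\eta$ is a line bundle. Its degree is $2g-2+a$.

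By Rosenlicht's description, the stalk of $\omega_X$ at $0$ consists of the rational forms $\alpha$ such that $\operatorname{Res}_0(f\alpha)=0$ for all $f\in\mathcal O_{X,0}$. Since $b_i$ is a gap, $\alpha_i=t^{-b_i-1}dt$ is a global section of $\omega_X$. It vanishes to order $b_i-1$ at $\infty$. Define sections of $\mathcal L|_X$ by
$$s_1=(1+t^{a+b_1-1})\,\alpha_1,\qquad s_i=\alpha_i\quad(2\le i\le q).$$
On $\mathbb P^1$ these forms generate the line bundle $\Omega_{\mathbb P^1}((b_q+1)[0]+a[\infty])$, of degree $b_q-1+a$. Indeed, $s_q$ generates it on $\mathbb A^1$, and $s_1$ generates it at $\infty$. In particular, the $s_i$ generate $\mathcal L|_X$ away from $0$.

The lifts of $s$ to $H^0(\mathcal L)^q$ form a coset of $\pi H^0(\mathcal L)^q$. This coset is Zariski dense in $H^0(\mathcal L_\eta)^q$. Since $q\geq2$, the tuples that generate $\mathcal L_\eta$ form a nonempty open set. So we can choose a lift $\hat s$ that generates $\mathcal L_\eta$.

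**Step 2: semicontinuity.** Let $\mathcal E$ be the image of $\partial_{\hat s}$ on $\mathcal X$, and let $E$ be the image of $\partial_s$ on $X$. The sheaf $\mathcal E$ has no $\pi$-torsion, so it is $R$-flat. By Lemma 2.2, it is a subbundle away from the point $0$. The natural surjection $\mathcal E|_X\to E$ therefore has a kernel of finite length, and
$$\chi(E)\le\chi(\mathcal E|_X)=\chi(\mathcal E_\eta)=\rho(1-g)+\rho'(2g-2+a).$$
Let $\widetilde E$ be the image of $\partial_s$ on $\mathbb P^1$. By Lemma 2.2,
$$\chi(\widetilde E)=\rho+\rho'(b_q-1+a).$$
We have $E\subseteq\nu_*\widetilde E$, with equality away from $0$. Subtracting gives
$$\operatorname{length}(\nu_*\widetilde E/E)\ge\rho g-\rho'(2g-1-b_q).$$

**Step 3: the length equals $\Delta$.** The matrix $D=\operatorname{diag}(1+t^{a+b_1-1},1,\dots,1)$ is invertible over $\mathcal O_{X,0}$, and $\partial_\alpha\circ\bigwedge^jD=\bigwedge^{j-1}D\circ\partial_s$. So we may compute the length with $\alpha$ in place of $s$. It is the dimension of
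$$\partial_\alpha\big(\textstyle\bigwedge^jk^q\otimes k[t]\big)\Big/\partial_\alpha\big(\bigwedge^jk^q\otimes k[S]\big).$$
Give $t^ne_J$ and $t^ne_J\,dt/t$ the weight $n-b_J$. Then
$$\partial_\alpha(t^{w+b_I}e_I)=\sum_{i\in I}\pm\, t^{w+b_{I\setminus i}}e_{I\setminus i}\,\frac{dt}t .$$
Thus $\partial_\alpha$ preserves weights, and in each weight it is given by the matrix of $\partial$. In weight $w$, the two images have dimensions $\operatorname{rk}\mathcal F_{\mathbb N}(w)$ and $\operatorname{rk}\mathcal F_S(w)$. Summing over $w$ finishes the proof. ∎

**Remark.** Take all $g$ gaps and $j=q-1$. Then $\operatorname{rk}\mathcal F=\min(|\mathcal F|,q-1)$, and (2) says that $G+G$ has at most $3g-1-F$ elements that are $\ge F$. This implies Buchweitz's inequality $|G+G|\le3g-3$. We will instead take $j/q=3/5$.

**Corollary 2.3.** *Under the hypotheses of Theorem 2.1,*
$$\sum_{w\in\mathbb Z}\operatorname{ex}\mathcal F_S(w)\ \le\ \frac{q-j}{q-1}\,(2g-1-b_q)+j(b_q-b_1). \tag{3}$$

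*Proof.* Each $I$ lies in $\mathcal F_{\mathbb N}(w)\setminus\mathcal F_S(w)$ for exactly $g$ values of $w$. Hence
$$\sum_w\operatorname{ex}\mathcal F_S(w)-\sum_w\operatorname{ex}\mathcal F_{\mathbb N}(w)=g-\frac\Delta\rho\le\frac{\rho'}\rho(2g-1-b_q).$$
The family $\mathcal F_{\mathbb N}(w)$ is $\emptyset$ or $\mathcal I$ for all but $\max b_I-\min b_I\le j(b_q-b_1)$ values of $w$. Now apply (1). ∎

The following heuristic, which is not used in the proofs, explains why (3) usually fails. A typical semigroup has $F\approx2m$, and on $[m,2m]$ it looks like a random set of density $p=1/\varphi$. So $2g-F\approx2(1-p)m$. Choose the $b_i$ near $F$. If $j/q<p$, we expect about $m$ of the families $\mathcal F_S(w)$ to have density $p$ and nearly full rank. The left side of (3) is then about $(1-p)m$, and the right side is about $2(1-j/q)(1-p)m$. This is a contradiction when $\frac12<j/q<p$.

## 3. Ranks of random families

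From now on $q$ is a multiple of $5$ and $j=3q/5$, so $\rho=\frac35N$. Let $\mathcal F_p\subseteq\mathcal I$ contain each $I$ independently with probability $p$. We use three standard inequalities.

**(T)** (Talagrand [Ta, Corollary 1.2].) There is an absolute constant $c_0>0$ with the following property. Let $h(p)$ be the probability of an increasing event under the $p$-biased product measure on a discrete cube. If each coordinate is pivotal with probability at most $\iota<1$, then $h'(p)\ge c_0\log(1/\iota)\,h(p)(1-h(p))$.

**(M)** (Bounded differences [Mc].) Let $Y$ be a function of $N$ independent variables that changes by at most $\gamma$ when one variable changes. Then $\mathbb Ee^{-\xi Y}\le\exp(-\xi\,\mathbb EY+\xi^2\gamma^2N/8)$ for all real $\xi$.

**(F)** (Finner [Fi].) Let $f_w$ be finitely many nonnegative functions of independent variables, with each variable used by at most $N$ of the functions. Then $\mathbb E\prod_wf_w\le\prod_w(\mathbb Ef_w^N)^{1/N}$.

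The proof of the next lemma follows the argument that highly symmetric codes achieve capacity on the erasure channel [KK+, KCP].

**Lemma 3.1.** *For $p\ge\frac35$, we have $\mathbb E\operatorname{rk}\mathcal F_p\ge(\frac35-o(1))N$ as $q\to\infty$, uniformly in the field $k$.*

*Proof.* By monotonicity, it suffices to prove the bound at $\theta=\frac35$. Fix $I_0\in\mathcal I$. For $p\in[0,1]$, let $h(p)$ be the probability of the increasing event
$$\partial e_{I_0}\in\operatorname{span}\{\partial e_I:I\in\mathcal F_p\setminus\{I_0\}\}.$$
The symmetric group on $q$ letters preserves $\operatorname{rk}$ and is transitive on $\mathcal I$. Therefore
$$\frac d{dp}\mathbb E\operatorname{rk}\mathcal F_p=\sum_I\mathbb E\big[\operatorname{rk}(\mathcal F_p\cup\{I\})-\operatorname{rk}(\mathcal F_p\setminus\{I\})\big]=N(1-h(p)).$$
So $\int_0^1(1-h)=\theta$. It follows that $\mathbb E\operatorname{rk}\mathcal F_\theta=(\theta-\delta)N$, where
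$$\delta=\int_0^\theta h=\int_\theta^1(1-h).$$
If $h(\theta)\le\frac12$, then $h\le2h(1-h)$ on $[0,\theta]$. Otherwise $1-h\le2h(1-h)$ on $[\theta,1]$. In both cases $\delta\le2\int_0^1h(1-h)$.

For $I\ne I_0$, let $\iota_I$ be the probability that $I$ is pivotal for the event. The functions $(1_{I\in\mathcal F_p}-p)/\sqrt{p(1-p)}$ are orthonormal. Their inner products with the indicator of the event are $\sqrt{p(1-p)}\,\iota_I$. Bessel's inequality gives $p(1-p)\sum_I\iota_I^2\le1$.

The number $\iota_I$ is constant on orbits of the stabilizer of $I_0$. The orbit of $I$ has size $\binom ji\binom{q-j}i$, where $i=|I\setminus I_0|$. This size is at least $j$, because $1\le i\le q-j<j$. Hence $\iota_I\le(p(1-p)j)^{-1/2}$.

Fix $0<\varepsilon<\frac12$. By (T), for large $q$ we have $h'\ge\Lambda_q\,h(1-h)$ on $[\varepsilon,1-\varepsilon]$, where $\Lambda_q\to\infty$ independently of $k$. Thus $\int_0^1h(1-h)\le2\varepsilon+1/\Lambda_q$, and so $\delta\to0$. ∎

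Fix the constants
$$x=0.6212,\qquad\lambda=0.095,\qquad y=xe^{2\lambda/5}=0.645259\ldots$$
They satisfy
$$1.5494<1/y<1/x<1.61. \tag{4}$$

**Lemma 3.2.** *For all sufficiently large $q$ and every field $k$,*
$$Z:=\sum_{\mathcal F\subseteq\mathcal I}x^{|\mathcal F|}\,y^{2(N-|\mathcal F|)}\,e^{-\lambda N\operatorname{ex}\mathcal F}<1 .$$

*Proof.* Put $Y(\mathcal F)=\operatorname{rk}\mathcal F-\frac12|\mathcal F|$. Adding one element changes $Y$ by $\pm\frac12$, and $N\operatorname{ex}\mathcal F=\frac53Y(\mathcal F)-\frac16|\mathcal F|$. Put $\xi=5\lambda/3$ and
$$z_1=xe^{\lambda/6}=0.631113\ldots,\qquad z_2=y^2=0.416360\ldots,\qquad p=\frac{z_1}{z_1+z_2}=0.602510\ldots$$
Then $Z=(z_1+z_2)^N\,\mathbb Ee^{-\xi Y(\mathcal F_p)}$. Since $p>\frac35$, Lemma 3.1 and (M) give
$$\frac{\log Z}N\le\log(z_1+z_2)+\frac{\xi^2}{32}-\xi\Big(\frac35-\frac p2\Big)+o(1).$$
Here $\log(z_1+z_2)<0.04639$, $\ \xi^2/32<0.00079$, and $\xi(\frac35-\frac p2)>0.04730$. So the right side is negative for large $q$. ∎

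## 4. Proof of Theorem B

### Kunz words

The *Kunz word* of $S$ is $\kappa=\kappa_1\cdots\kappa_{m-1}$, where $\kappa_i$ is the number of gaps congruent to $i$ modulo $m$. For $a\geq 0$, the integer $am+i$ is a gap exactly when $a<\kappa_i$. So $\kappa$ determines $S$.

For a word $u$, write $|u|$ for its length, $\|u\|$ for the sum of its letters, and $|u|_a$ for the number of letters equal to $a$. Thus $\|\kappa\|=g$ and $|\kappa|=m-1\le g$.

A word in the letters $1,2,3$ is a Kunz word exactly when there are no $i,i'$ with $\kappa_i=\kappa_{i'}=1$ and $\kappa_{i+i'}=3$. This condition passes to prefixes. Such a word is called *stressed* if it ends in $3$. We use the following theorem.

**(Z)** (Zhu [Zhu, Theorem 1.5].) The number of stressed words with sum $g$ is $O(1.5494^g)$. So is the number of Kunz words with sum $g$ that contain a letter $\ge4$.

### Parameters and patterns

Fix $\varepsilon>0$. Choose $q>2/\varepsilon$ large enough for Lemma 3.2, and put $K=3^q$. For an integer $L\geq K$, put $d=2K(g/L+1)$. Fix $L$ so large that, for all large $g$,
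$$\frac gq+4d+qL\le\varepsilon g,\qquad\sum_{i\le d}\binom gi2^i\le e^{\varepsilon g}. \tag{5}$$
Implied constants below may depend on $\varepsilon$, $q$ and $L$, but not on $g$.

Any set of $K$ integers contains $q$ integers whose subset sums are all distinct. Indeed, take a maximal subset with distinct subset sums, say of size $r$. Every element of the set is a combination of its members with coefficients $0,\pm1$. So $K\le3^r$, and $r\ge q$.

A *pattern* consists of:

- integers $0=\beta_1<\dots<\beta_q<L$ with distinct subset sums; and
- the function $\operatorname{ex}$ on subsets of $\mathcal I$ arising from some field.

There are finitely many patterns. For a pattern and a word $v$ in the letters $1,2$, define
$$\Phi(v)=\sum_{w=1}^{|v|-jL}\operatorname{ex}\{I\in\mathcal I:v_{w+\beta_I}=1\}.$$
An empty sum is zero.

**Lemma 4.1.** *For every pattern, the series $\sum_vx^{|v|_1}y^{2|v|_2}e^{-\lambda\Phi(v)}$, taken over all words $v$ in the letters $1,2$, converges.*

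*Proof.* Fix a length $\ell\ge jL$, and put $\zeta=x+y^2$. Choose the letters of $v$ independently, each equal to $1$ with probability $x/\zeta$. Write $e^{-\lambda\Phi(v)}=\prod_wf_w$, with one factor for each term of $\Phi$.

Each letter is used by at most $N$ factors. Since the $\beta_I$ are distinct, each factor depends on $N$ distinct letters, so $\mathbb Ef_w^N=Z/\zeta^N$. By (F), the words of length $\ell$ contribute
$$\zeta^\ell\,\mathbb E\prod_wf_w\le\zeta^\ell\,(Z^{1/N}/\zeta)^{\ell-jL}=\zeta^{jL}Z^{(\ell-jL)/N}.$$
This is summable in $\ell$, because $Z<1$. ∎

**Lemma 4.2.** *Let $S$ be admissible of sufficiently large genus $g$, and suppose that all letters of its Kunz word $\kappa$ are at most $3$. By lowering at most $d$ letters of $\kappa$, one can obtain a word $u\,v\,1^\tau$ such that $u$ is empty or stressed, $v$ is a word in the letters $1,2$, and for some pattern*
$$\Phi(v)\le\tfrac25Q+\varepsilon g,\qquad\text{where } Q=\|u\|+2|v|_2+\tau . \tag{6}$$

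*Proof.* Cut $\kappa$ into consecutive blocks of length $L$, the last possibly shorter. There are at most $g/L+1$ blocks. Call a block *$a$-rich* if it contains at least $K$ letters equal to $a$.

If no block is $2$-rich or $3$-rich, lower every letter to $1$ and take $u$ and $v$ empty. This changes at most $d$ letters, and (6) is trivial. Otherwise we are in one of two cases.

*Case 1: some block is $3$-rich.* Take the last such block. Let $u$ be the prefix of $\kappa$ ending at the last $3$ of this block. Let $v$ be the rest of $\kappa$, with each $3$ lowered to $2$. Put $\tau=0$.

The positions $i$ in this block with $\kappa_i=3$ give at least $K$ gaps $2m+i$. Choose $b_1<\dots<b_q$ among them with distinct subset sums. Since $m=|u|+|v|+1$ and $\|u\|\le3|u|$,
$$b_q\ge2m+|u|-L\ge3|u|+2|v|-L\ge\|u\|+2|v|-L .$$

*Case 2: no block is $3$-rich, but some block is $2$-rich.* Take the last $2$-rich block. Let $u$ be empty. Let $v$ be the prefix of $\kappa$ through the end of this block, with each $3$ lowered to $2$. Replace the remaining $\tau$ letters by $1$.

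The positions $i$ in this block with $\kappa_i=2$ give at least $K$ gaps $m+i$. Choose $b_1<\dots<b_q$ among them with distinct subset sums. Since $m=|v|+\tau+1$,
$$b_q\ge m+|v|-L\ge2|v|+\tau-L .$$

In both cases we have $b_q-b_1<L$ and
$$b_q\ge\|u\|+2|v|+\tau-L .$$
We changed fewer than $2K$ letters in each block, hence at most $d$ in all. Therefore $g\le\|u\|+|v|+|v|_2+\tau+2d$, and
$$2g-1-b_q\le Q+4d+L .$$

Take the pattern with $\beta_i=b_i-b_1$ and a field over which $S$ is admissible. By construction, $v_i=1$ exactly when $m+|u|+i\in S$. So for $1\le w\le|v|-jL$,
$$\{I:v_{w+\beta_I}=1\}=\mathcal F_S(m+|u|+w-jb_1).$$
Excesses are nonnegative, so $\Phi(v)$ is at most the left side of (3). We also have $\frac{q-j}{q-1}\le\frac25+\frac1q\le1$ and $Q\le g$. Corollary 2.3 now gives
$$\Phi(v)\le\tfrac25Q+\frac gq+4d+L+jL .$$
Together with (5), this proves (6). ∎

### The count

Fix a pattern. Consider triples $(u,v,\tau)$ as in Lemma 4.2. Each satisfies $\|u\|+\|v\|+\tau\le g$ and (6). Since $x<1$ and $y=xe^{2\lambda/5}$,
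$$1\le x^{\|u\|+\|v\|+\tau-g}\,e^{\lambda(\frac25Q+\varepsilon g-\Phi(v))}
=x^{-g}e^{\lambda\varepsilon g}\cdot y^{\|u\|}\cdot y^\tau\cdot x^{|v|_1}y^{2|v|_2}e^{-\lambda\Phi(v)} .$$
So the number of these triples is at most
$$x^{-g}e^{\lambda\varepsilon g}\Big(\sum_{u\text{ empty or stressed}}y^{\|u\|}\Big)\Big(\sum_{\tau\ge0}y^\tau\Big)\Big(\sum_vx^{|v|_1}y^{2|v|_2}e^{-\lambda\Phi(v)}\Big).$$
The first series converges by (Z) and (4). The second is geometric. The third converges by Lemma 4.1.

There are finitely many patterns. By (5), each triple arises from at most $e^{\varepsilon g}$ words $\kappa$. The Kunz words with a letter $\geq4$ are bounded by (Z). Hence the number of admissible semigroups of genus $g$ is
$$O\big(x^{-g}e^{(1+\lambda)\varepsilon g}\big)+O(1.5494^g).$$
Since $1/x<1.61$, taking $\varepsilon$ small proves Theorem B, and with it the upper bound in Theorem A. ∎

## 5. The lower bound

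We work over $\mathbb C$. We build one curve carrying many ideals with different sets of pole orders, and then turn these ideals into semigroups by taking double covers. The double cover step is a standard device; see for example [CPZ].

**A tower of curves.** Put $A_0=\mathbb C[T]$ and $x_0=1$. For general constants $c_i$, define
$$A_i=A_{i-1}[x_i]/(x_i^2-1-c_iTx_{i-1}).$$
We claim that $\operatorname{Spec}A_i$ is a smooth projective curve $C_i$ minus one point. We also claim that, at this point, $T$ has pole order $2^i$ and $x_h$ has pole order $2^i-2^{i-h}$ for $0\le h\le i$.

This is clear for $i=0$. If it holds for $i-1$, then $1+c_iTx_{i-1}$ has one pole on $C_{i-1}$, of odd order $2^i-1$. For general $c_i$ it has $2^i-1$ simple zeros. So $C_i\to C_{i-1}$ is a double cover branched at these zeros and at the pole, and the claim follows for $i$.

By Riemann–Hurwitz, the genera satisfy $g_i=2g_{i-1}-1+2^{i-1}$. Hence
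$$g_i=(i-2)2^{i-1}+1 .$$

Fix $r\geq 2$. Write $A=A_r$, let $P$ be the point at infinity of $C_r$, and let $H$ be its Weierstrass semigroup. For $I\subseteq\{1,\dots,r\}$, the function $y_I=\prod_{h\in I}(x_h-1)$ has pole order
$$a_I=2^r|I|-\sum_{h\in I}2^{r-h}.$$
These orders are pairwise incongruent modulo $2^r$. The $y_I$ form a $\mathbb C[T]$-basis of $A$. So the functions $T^ly_I$ form a $\mathbb C$-basis of $A$ with distinct pole orders.

**Ideals.** For $J\subseteq\{1,\dots,r\}$, let $P_J$ be the point where $T=0$, $x_h=-1$ for $h\in J$, and $x_h=1$ for $h\notin J$. Then $y_I(P_J)\ne0$ exactly when $I\subseteq J$.

Let $\mathcal D$ be a family of subsets of $\{1,\dots,r\}$ that is closed under taking subsets. Put $\Gamma=\sum_{J\in\mathcal D}P_J$. The ideal $\mathfrak a\subseteq A$ of $\Gamma$ has codimension $|\mathcal D|$. It contains every basis element $T^ly_I$ other than the $y_I$ with $I\in\mathcal D$, so these elements form a basis of $\mathfrak a$. The set of pole orders of $\mathfrak a$ is therefore
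$$H_{\mathcal D}=H\setminus\{a_I:I\in\mathcal D\}.$$

**Double covers.** Let $g\ge3g_r$. Put $n=g-2g_r+1$ and $e=n-|\mathcal D|$. The divisor $2\Gamma+(2e-1)P$ has degree $2n-1\ge2g_r+1$, so it is very ample. Hence there is a rational function $f$ with
$$\operatorname{div}f=B-2\Gamma-(2e-1)P,$$
where $B$ is reduced, effective, and disjoint from $\Gamma$ and $P$.

The double cover of $C_r$ defined by $\sqrt f$ is branched at the $2n$ points of $B+P$. Its genus is $2g_r-1+n=g$. Let $\widetilde P$ be the point over $P$. Decomposing under the involution shows that the ring of functions regular away from $\widetilde P$ is $A\oplus\mathfrak a\sqrt f$. So the Weierstrass semigroup of $\widetilde P$ is
$$\{2s:s\in H\}\ \cup\ \{2s+2e-1:s\in H_{\mathcal D}\}.$$
Once $|\mathcal D|$ is fixed, the odd elements of this semigroup determine $\mathcal D$.

Put $M=\binom r{\lfloor r/2\rfloor}$. Let $\mathcal D$ consist of all sets of size less than $\lfloor r/2\rfloor$, together with any $\lfloor M/2\rfloor$ sets of size $\lfloor r/2\rfloor$. This gives
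$$W_g\ge\binom M{\lfloor M/2\rfloor}\ge\frac{2^M}{M+1}.$$
Finally, take $r$ maximal with $3g_r\le g$. Then $r\asymp\log g$ and $2^r\asymp g/\log g$. So $M\asymp2^r/\sqrt r\asymp g/(\log g)^{3/2}$. This completes the proof of Theorem A. ∎

The constant $1.61$ has not been optimized. Theorem A leaves open whether $W_g$ grows exponentially or $W_g=e^{o(g)}$.
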